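# A diamagnetic upper limit for the number of bound states in an attractive potential

Claude

*Autonomous unpublished manuscript*

*Summary*

In three and four dimensions a magnetic field can multiply the number of bound states of an attractive potential by at most a universal factor. No symmetry, smoothness or smallness of the potential or of the field is required, and the coupling constant is the same on both sides of the comparison. The statement is false in every dimension larger than four. In every dimension from three upward it is also false if the states are counted below a negative energy.

## I. INTRODUCTION AND MAIN RESULTS

Upper and lower limits for the number of bound states of a potential have been studied since the work of Jost and Pais, Bargmann, Birman and Schwinger [1]. The most stringent ones concern central potentials and rest on Sturm's oscillation theorem. Thus Brau and Calogero [2] showed that, for a monotonic potential, the number of S-wave bound states differs from its semiclassical value by at most an explicit logarithmic term. A general magnetic field destroys the two ingredients of such results, since the variables no longer separate and the wave functions are no longer real. In this paper we show that every upper limit for an attractive potential in three dimensions nevertheless survives in an arbitrary magnetic field, up to a universal factor.

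We use units in which $\hbar^2/(2m)=1$ and write the Hamiltonian in $\mathbb R^d$, $d\ge3$, as $(-i\nabla-A)^2-V$. The potential is *attractive*, $V\ge0$, and locally integrable. The vector potential $A$ is real and locally square integrable. We denote by $N(A,V)$ the supremum of the dimensions of the subspaces of $C_c^\infty(\mathbb R^d)$ on which the form

$$Q_{A,V}[u]=\int\left(|(\nabla-iA)u|^2-V|u|^2\right)dx \tag{1.1}$$

is negative definite. When this form defines a semibounded operator with discrete negative spectrum, $N(A,V)$ is the number of its bound states. For $E\le0$ we define $N_E(A,V)$ in the same way from $Q_{A,V}[u]-E\|u\|^2$.

We first recall the relevant earlier results. The diamagnetic inequality [3,4] says that a magnetic field cannot lower the ground state energy, so that

$$\text{D:}\qquad N(0,V)=0\quad\Longrightarrow\quad N(A,V)=0 . \tag{1.2}$$

Excited levels can be lowered: Avron, Herbst and Simon [3] observed that a magnetic field may increase the number of bound states. Certain particular limits do persist, most importantly that of Cwikel, Lieb and Rozenblum [5], whose magnetic version [3,4] reads

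$$\text{CLR:}\qquad N(A,V)\le C_d\int V^{d/2}\,dx . \tag{1.3}$$

Rozenblum [6] and Frank [7] proved general theorems that transfer such estimates to the magnetic case by semigroup domination. Their input is a nonmagnetic estimate valid for a whole family of coupling constants or energies, rather than the number of bound states of the given potential.

For $A=0$, the theory of Maz'ya, Fefferman and Phong, and Kerman and Sawyer [8] gives upper and lower limits in terms of families of cubes. Magnetic estimates of this type are due to Shen and to Poggi [9], and related two-sided estimates are given in [10]. The upper and lower limits obtained in these ways match only after the coupling constant or the energy has been changed. Such a change can alter the number of bound states by an arbitrarily large factor (see Section II).

These results leave open the natural question raised by (1.2): does the number of bound states without the field limit the number with the field? To our knowledge this has not been settled in the literature even for potentials with a single bound state. We now state our results, which answer the question in every dimension $d\ge 3$.

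We say that an open set $\Omega$ *binds* if $Q_{0,V}[u]<0$ for some $u\in C_c^\infty(\Omega)$. A *shell* is a set $\{r<|x-a|<R\}$ with arbitrary centre $a$ and $0\le r<R\le\infty$. Let $P(V)$ be the supremum of the number of pairwise disjoint binding shells. These shells play the role of the intervals between consecutive zeros in Sturm's theory. Functions with disjoint supports are orthogonal for the form (1.1), so $P(V)\le N(0,V)$.

**Theorem 1.** *Let $d=3$ or $d=4$. There is an absolute constant $C$ such that, for all $V\ge0$ and all $A$,*

$$N(A,V)\;\le\;C\,P(V)\;\le\;C\,N(0,V). \tag{1.4}$$

This extends (1.2) from the ground state to the whole counting function. It can also be expressed through the critical coupling constants $g_k(A)=\inf\{g>0:N(A,gV)\ge k\}$. Taking $C$ to be an integer, we have

$$g_{Ck+1}(A)\ge g_{k+1}(0),\qquad k=0,1,2,\dots, \tag{1.5}$$

and the case $k=0$ is (1.2).

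The restrictions to $d\le4$ and to zero energy are both necessary.

**Theorem 2.** *Suppose either that $d\ge5$ and $E=0$, or that $d\ge3$ and $E<0$. For every $n$ there are a bounded, compactly supported $V\ge0$ and a smooth, compactly supported $A$ such that*

$$N_E(0,V)=1,\qquad N_E(A,V)\ge n . \tag{1.6}$$

In higher dimensions an arbitrarily small increase of the coupling constant restores the comparison.

**Theorem 3.** *Let $d\ge5$ and $0<\varepsilon\le1$. For all $V\ge0$ and all $A$,*

$$N(A,V)\le C_d\,\varepsilon^{4-d}\,N\big(0,(1+\varepsilon)V\big). \tag{1.7}$$

The constants produced by our proof are large, and we have not evaluated them. We do not claim that the power of $\varepsilon$ in (1.7) is optimal.

In Section II we test Theorem 1 on some examples. In Section III we prove the three theorems. In Section IV we extend Theorem 1 to relativistic kinematics.

## II. TESTS

In this Section $d=3$, the vector potential is arbitrary, and $C$ is the constant of (1.4).

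The first test is provided by central potentials. If $N_l$ is the number of $l$-wave bound states in the absence of the field, then

$$N(A,V)\le C\sum_{l\ge0}(2l+1)N_l . \tag{2.1}$$

Any partial-wave upper limit may be inserted on the right, although the field has no symmetry. If $r^2V(r)\le9/4$, Hardy's inequality gives $N_l=0$ for $l\ge1$. The S-wave limits of [2] then control by themselves the total number of bound states in every magnetic field.

The second test is the shifted and truncated inverse square potential of [2]:

$$V(r)=g^2(1+r)^{-2}\quad(r\le a),\qquad V(r)=0\quad(r>a). \tag{2.2}$$

For $g>1/2$, $N_0$ is the integer part of

$$\frac{1}{2\pi}\left[\lambda\log(1+a)+2\arctan\lambda\right],\qquad \lambda=(4g^2-1)^{1/2}. \tag{2.3}$$

Choose $\lambda=2\pi/\log(1+a)$ with $a$ large. Then $N(0,V)=N_0=1$, so Theorem 1 gives $N(A,V)\le C$ uniformly in $a$. The CLR limit diverges like $\log a$. By (2.3), $N(0,(1+\varepsilon)V)$ also diverges for every fixed $\varepsilon>0$. Hence no comparison that enlarges the coupling constant by a fixed factor can give this conclusion.

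The third test is not central. Fix $\varepsilon>0$. Take one square well with exactly one bound state and no zero-energy resonance. Take also $k$ strictly subcritical square wells, each of which binds when its depth is multiplied by $1+\varepsilon$. When the wells are far apart, the Birman–Schwinger operator is close in norm to the direct sum of those of the single wells. Therefore

$$N(0,V)=1,\qquad N(0,(1+\varepsilon)V)\ge k+1 . \tag{2.4}$$

Again $N(A,V)\le C$, whereas the CLR limit grows proportionally to $k$.

Finally, the Pauli operator with magnetic field $\mathbf B=\nabla\times A$ and potential $-V$ is bounded below by two copies of $(-i\nabla-A)^2-|\mathbf B|-V$. It therefore has at most $2C\,N(0,V+|\mathbf B|)$ negative eigenvalues.

## III. PROOFS

To prove Theorem 1 we find a set of $O(P)$ points away from which nothing binds. We then split the magnetic Green function into three parts. One is dominated by the Green functions of regions that do not bind, one is a bounded short-range error, and one is a long-range part. The first two are handled together by Lemma 1, and the third by (1.3) applied to an auxiliary potential.

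Several classical devices are used: the Schur test, the Hilbert–Schmidt argument of Birman and Schwinger [1], and the hierarchical clustering of a finite set [11]. Packings by shells were used to obtain lower limits by Korevaar and by Grigor'yan, Netrusov and Yau [12]. The idea of simulating a graph, on which the proof of Theorem 2 is based, goes back to Colin de Verdière [13].

Until the proof of Theorem 2, $c$ and $C$ denote positive constants depending only on $d$, and $\alpha=d-2$.

### A. Preliminaries

Suppose that (1.1) is negative definite on a finite-dimensional subspace of $C_c^\infty$. It remains so if $V$ is replaced by $\min(V,k)1_{\{|x|<k\}}$ with $k$ large, and $A$ by a smooth compactly supported field close enough to it in $L^2_{\rm loc}$. This replacement does not increase $P(V)$. In proving Theorems 1 and 3 we may therefore assume that $V$ is bounded with compact support and that $A\in C_c^\infty$.

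Let $G(x,y)=c_d|x-y|^{-\alpha}$ be the Green function of $-\Delta$, and $G_A$ that of $L=(-i\nabla-A)^2$. Besides (1.3) we use the following standard facts [3,4].

(a) The kernel $G_A$ is Hermitian and smooth off the diagonal, and $|G_A|\le G$.

(b) If $Lu=0$ in an open set, then $|u|$ is subharmonic there (Kato's inequality).

(c) For $0\le W\in L^{d/2}$, $N(A,W)$ is the number of eigenvalues larger than 1 of the compact operator $K_W=W^{1/2}G_AW^{1/2}$ (the Birman–Schwinger principle). By (a) and the Hardy–Littlewood–Sobolev inequality, $\|K_W\|\le C\|W\|_{d/2}$.

(d) If $\Omega$ does not bind and $G_\Omega$ is the Dirichlet Green function of $-\Delta$ in $\Omega$, then $0\le V^{1/2}G_\Omega V^{1/2}\le1$.

A point has zero capacity, so removing it from an open set does not affect binding. In particular, $P(V)=0$ implies that $\mathbb R^d$ does not bind, and then $N(A,V)=0$ by (1.2). We assume from now on that $1\le P(V)<\infty$.

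### B. A counting lemma

The following lemma is what permits us to keep the coupling constant unchanged. The operator $B$ in it may have norm exactly 1.

**Lemma 1.** *Let a $\sigma$-finite measure space be divided into finitely many cells $D_a$. Let $\sim$ be a reflexive and symmetric relation between cells, which holds for $J$ ordered pairs, and write $x\sim y$ when the cells of $x$ and $y$ are related. Let $b>0$ be square integrable. Let $B$ be an operator on $L^2$ with nonnegative symmetric kernel and $\|B\|\le1$, such that for some $c_1>0$*

$$B(x,y)\ge c_1\,b(x)b(y)\qquad\text{when }x,y\text{ lie in the same cell}. \tag{3.1}$$

*If a Hermitian kernel $K$ satisfies*

$$|K(x,y)|\le B(x,y)+C_1\,b(x)b(y)\,1_{x\sim y}, \tag{3.2}$$

*then every subspace on which $K-1$ is positive definite has dimension at most $(1+C_1/c_1)^2J$.*

*Proof.* We discard the cells of measure zero. Consider a finite-dimensional subspace on which $K-1$ is positive definite. Then $K-\lambda$ is positive definite on it for some $\lambda>1$. The function $h=\sum_{j\ge0}\lambda^{-j}B^jb$ is positive and square integrable, and $Bh\le\lambda h$. Set

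$$m_a=\int_{D_a}bh,\qquad w(x)=c_1m_a\,b(x)/h(x)\quad(x\in D_a). \tag{3.3}$$

Let $B'$ be obtained from $B$ by subtracting $c_1b(x)b(y)$ on each $D_a\times D_a$. Its kernel is nonnegative, and $B'h\le(\lambda-w)h$.

By (3.2), $|K|$ is bounded by the sum of the two kernels $B'$ and $(C_1+c_1)b(x)b(y)1_{x\sim y}$. Splitting $K$ pointwise in proportion to them, we write $K=K'+K''$ with both terms Hermitian and

$$|K'|\le B',\qquad |K''(x,y)|\le(C_1+c_1)\,b(x)b(y)\,1_{x\sim y}. \tag{3.4}$$

The Schur test gives

$$\langle f,K'f\rangle\le\int|f|^2\,\frac{B'h}{h}\le\lambda\|f\|^2-\int w|f|^2 . \tag{3.5}$$

Hence $\langle f,K''f\rangle>\int w|f|^2$ for every nonzero $f$ in the subspace. Its dimension is therefore at most the squared Hilbert–Schmidt norm of $w^{-1/2}K''w^{-1/2}$. By (3.3) and (3.4) this does not exceed

$$\left(1+\frac{C_1}{c_1}\right)^2\sum_{a\sim a'}\int_{D_a}\frac{bh}{m_a}\int_{D_{a'}}\frac{bh}{m_{a'}}=\left(1+\frac{C_1}{c_1}\right)^2J .\qquad\blacksquare$$

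### C. A finite set that controls all binding shells

For a shell $S=\{r<|x-a|<R\}$ we write $2S=\{r/2<|x-a|<2R\}$.

**Lemma 2.** *There is a set $X$ of $n$ points, $2\le n\le C\,P(V)$, such that no shell $S$ with $2S\cap X=\emptyset$ binds.*

*Proof.* Every binding shell contains a bounded concentric binding shell, so it suffices to consider bounded shells. Start with any two points as $X$. Call a binding shell admissible if its double misses the current set $X$.

If admissible shells exist, the infimum $R_*$ of their outer radii is positive, because $V$ is bounded. Select one with outer radius $R<2R_*$, and let $a$ be its centre. Add to $X$ at most $C$ points, in such a way that every point of the ball $B(a,2R)$ is within $R/8$ of one of them. Then repeat.

We claim that a shell $S'=\{r'<|x-a'|<R'\}$ selected at a later step does not meet $B(a,R)$. It was already admissible at the present step, so $R'>R/2$. Suppose that $z\in S'\cap B(a,R)$. Move $z$ radially away from $a'$ to the point $z'$ with

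$$|z'-a'|=s=\max(|z-a'|,R/2).$$

Then $r'<s<R'$ and $z'\in B(a,2R)$. One of the added points lies within $R/8\le s/4$ of $z'$, and therefore in $2S'$. This contradicts the admissibility of $S'$.

The selected shells are thus disjoint, and the process stops after at most $P(V)$ steps. $\blacksquare$

### D. Geometry of the complement of $X$

Let $\delta(x)=\operatorname{dist}(x,X)$. For a nonempty $\Gamma\subset X$ put $r=\operatorname{diam}\Gamma$ and $R=\operatorname{dist}(\Gamma,X\setminus\Gamma)$, with $R=\infty$ if $\Gamma=X$. We call $\Gamma$ a *cluster* if $R\ge10^6r$.

Two clusters are nested or disjoint, since otherwise $r\ge R'\ge10^6r'$ and $r'\ge R\ge10^6r$ with $r,r'>0$. There are therefore fewer than $2n$ clusters. In each of them we fix a point $p$ and define the *necks*

$$T_\Gamma(t)=\{tr<|x-p|<R/t\},\qquad t\ge1 . \tag{3.6}$$

They do not meet $X$. The cases $r=0$ and $R=\infty$ are included, with the conventions $1/0=\infty$ and $1/\infty=0$. They do not occur together, since $n\ge2$.

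If $x\in T_\Gamma(3)$ and $s=|x-p|$, the points of $\Gamma$ are at distances between $2s/3$ and $4s/3$ from $x$, and the other points of $X$ are farther than $2s$. Thus $2s/3\le\delta(x)\le s$, and $\Gamma=\{q\in X:|q-x|\le2\delta(x)\}$. In particular the necks $T_\Gamma(3)$ are pairwise disjoint.

Let $Z$ be the complement of $X\cup\bigcup_\Gamma T_\Gamma(100)$.

**Lemma 3.** *If $\mathcal W\subset Z$ and the balls $B(z,\delta(z)/400)$, $z\in\mathcal W$, are disjoint, then $\mathcal W$ has at most $Cn$ elements.*

*Proof.* Let $z\in Z$, write $\delta=\delta(z)$, and let $q\in X$ be nearest to $z$. Put $M=10^4$. There is a point $q'\in X$ with $\delta/M\le|q-q'|\le M\delta$. Indeed, otherwise $\Gamma=X\cap B(q,\delta/M)$ would be a cluster with $z\in T_\Gamma(100)$.

Choose nested sets $X_{k+1}\subset X_k\subset X$, $k\in\mathbb Z$, with $X_k$ maximal among the subsets of $X$ whose mutual distances are at least $2^k$. Fix $j$ with $2^j\ge8M$, and let $2^k\le\delta<2^{k+1}$. The points $q$ and $q'$ are within $2^{k-j}$ of two points of $X_{k-j}$. These two points are distinct and closer to each other than $2^{k+j}$. Hence one of them, $y$, belongs to $X_{k-j}\setminus X_{k+j}$, and $|y-z|\le2M\delta$.

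Each $y\in X$ belongs to $X_{k-j}\setminus X_{k+j}$ for at most $2j$ values of $k$. By comparison of volumes, each pair $(y,k)$ arises from at most $C$ points of $\mathcal W$. $\blacksquare$

We fix a maximal such set $\mathcal W$. Since $\delta$ is 1-Lipschitz, the balls $B(z,\delta(z)/100)$, $z\in\mathcal W$, cover $Z$.

Let the index $i$ run over $\mathcal W$ and over the clusters, so that it takes at most $Cn$ values. To each index we attach a core $O_i$, a closed set $F_i$ and a domain $\Omega_i$:

$$\begin{aligned}
O_z&=B(z,\delta(z)/100), & F_z&=\overline{B(z,\delta(z)/50)}, & \Omega_z&=B(z,\delta(z)/2),\\
O_\Gamma&=T_\Gamma(100), & F_\Gamma&=\overline{T_\Gamma(50)}, & \Omega_\Gamma&=T_\Gamma(2).
\end{aligned} \tag{3.7}$$

The cores cover $\mathbb R^d\setminus X$. By Lemma 2, none of the $\Omega_i$ binds. Moreover $F_z$ never meets $T_\Gamma(200)$, since this would force $z\in T_\Gamma(100)$.

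Each $F_i$ meets at most $C$ of the others, for the following reasons. The sets $F_\Gamma$ are mutually disjoint. Intersecting balls $F_z$ have comparable radii, so they are counted by comparison of volumes. If $F_z$ meets $F_\Gamma$, then $z\in T_\Gamma(3)\setminus T_\Gamma(100)$. This determines $\Gamma$ from $z$. It also makes $\delta(z)$ and $|z-p|$ both comparable to $r$ or both comparable to $R$, which leaves at most $C$ points $z$ for each $\Gamma$.

We next introduce a length $\ell(x)$ and two of its powers:

$$\ell=\delta\ \text{ on }Z,\qquad \ell(x)=\min\left(R,\frac{|x-p|^2}{r}\right)\ \text{ on }T_\Gamma(100);\qquad \beta=\ell^{-\alpha/2},\quad U=\ell^{-2}. \tag{3.8}$$

The function $\ell$ has a positive lower bound. We have $\ell\ge\delta$ everywhere, and $\ell\le C\delta$ outside the necks $T_\Gamma(400)$. The inequality $\ell\le\min(R,|x-p|^2/r)$ holds on all of $F_\Gamma\setminus X$. Direct integration gives

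$$\int_{F_i}U^{d/2}\le C,\qquad\text{hence}\qquad\int_{\mathbb R^d} U^{d/2}\le Cn . \tag{3.9}$$

**Lemma 4.** *If $x,y\notin X$ do not lie in one and the same neck $T_\Gamma(200)$, then*

$$\ell(x)\ell(y)\le C\max\big(|x-y|,\delta(x)\big)^2 . \tag{3.10}$$

*Proof.* We first note that for any two distinct $q,q'\in X$,

$$\ell(y)\le2\,\frac{(|y-q|+|y-q'|)^2}{|q-q'|}. \tag{3.11}$$

The right-hand side is at least $2(|y-q|+|y-q'|)$. This proves (3.11) if $y\in Z$. It also proves it if $y\in T_{\Gamma'}(100)$ and one of $q,q'$ is outside $\Gamma'$, since that point is at distance at least $R'/2$ from $y$. If both points are in $\Gamma'$, the right-hand side is at least $|y-p'|^2/r'\ge\ell(y)$.

If neither $x$ nor $y$ lies in a neck $T_\Gamma(400)$, then (3.10) follows from $\ell\le C\delta$. Otherwise we prove the symmetric inequality $\ell(x)\ell(y)\le C|x-y|^2$, and we may assume that $x\in T_\Gamma(400)$ and $y\notin T_\Gamma(200)$. Put $s=|x-p|$ and $t=|y-p|$.

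If $t\le200r$, apply (3.11) to two points of $\Gamma$ at distance $r$. This gives $\ell(y)\le Cr$, while $\ell(x)\le s^2/r$ and $|x-y|\ge s/2$.

If $t\ge R/200$, apply (3.11) to $q\in\Gamma$ and $q'\notin\Gamma$ at distance $R$. This gives $\ell(y)\le Ct^2/R$, while $\ell(x)\le R$ and $|x-y|\ge t/2$. $\blacksquare$

Finally we define the cells. We divide $Z$ into measurable pieces, at most one for each $z\in\mathcal W$, the piece attached to $z$ being contained in $O_z$. We divide each $O_\Gamma$ into two pieces, according to which term realizes the minimum in (3.8). Empty pieces are discarded.

A cell $D_a$ is thus contained in a core $O_{i(a)}$, and we abbreviate $F_{i(a)}$ to $F_a$. We write $a\sim a'$ if $F_a$ meets $F_{a'}$. This relation holds for at most $Cn$ pairs.

### E. Localization of the nonmagnetic Green function

Choose Lipschitz functions $0\le\psi_i\le1$, equal to 1 on $O_i$ and supported in $F_i$, with $|\nabla\psi_i|\le C/\delta$. On $\mathbb R^d\setminus X$ put $\chi_i=\psi_i/(\sum_j\psi_j^2)^{1/2}$. The unit vector $\chi=(\chi_i)$ satisfies $|\nabla\chi|\le C/\delta$ and is constant on each $T_\Gamma(200)$. Also $\chi_i\ge c$ on $O_i$.

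The gradient bound gives $|\chi(x)-\chi(y)|\le C|x-y|/\max(|x-y|,\delta(x))$. By Lemma 4 it follows that, for all $x,y\notin X$,

$$|\chi(x)-\chi(y)|\le C\min(1,\xi),\qquad \xi=\frac{|x-y|}{\sqrt{\ell(x)\ell(y)}} . \tag{3.12}$$

In this notation $G(x,y)=c_d\,\beta(x)\beta(y)\,\xi^{-\alpha}$.

Let $G_i$ be the Dirichlet Green function of $\Omega_i$. For $x,y\in F_i\setminus X$ the maximum principle gives

$$0\le G-G_z\le c_d\left(\frac{3}{\delta(z)}\right)^{\alpha},\qquad
0\le G-G_\Gamma\le c_d\left[\left(\frac4R\right)^{\alpha}+\left(\frac{4r}{|x-p|\,|y-p|}\right)^{\alpha}\right]. \tag{3.13}$$

Indeed, the right-hand sides are harmonic in $x$ and exceed $G(x,y)$ on the boundary spheres. In the first case $|x-y|\le\delta(z)/25$. In the second case $|x-y|\le R/25$ and $r|x-y|\le|x-p|\,|y-p|/25$. In both cases we obtain

$$G_i\ge G/2,\qquad G-G_i\le C\beta(x)\beta(y). \tag{3.14}$$

Now define

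$$\Pi(x,y)=\sum_i\chi_i(x)\,G_i(x,y)\,\chi_i(y). \tag{3.15}$$

This kernel has three properties. First, by (d) and $\sum_i\chi_i^2=1$,

$$\|V^{1/2}\,\Pi\,V^{1/2}\|\le1 . \tag{3.16}$$

Second, if $x$ and $y$ lie in the same cell, then $\xi\le1$ by (3.8), and so by (3.14)

$$\Pi(x,y)\ge c\,G(x,y)\ge c\,\beta(x)\beta(y). \tag{3.17}$$

Third, we have the identity

$$G-\Pi=\tfrac12|\chi(x)-\chi(y)|^2\,G+\sum_i\chi_i(x)\chi_i(y)\,(G-G_i).$$

Together with (3.12) and (3.14) it gives, for all $x\ne y$ outside $X$,

$$G-\Pi\le C\beta(x)\beta(y)\left[1+\xi^{-\alpha}\min(1,\xi^2)\right]. \tag{3.18}$$

The bracket is bounded precisely when $\alpha\le2$. This is the only place where the condition $d\le4$ enters.

### F. The long-range part of the magnetic Green function

For a cell $D_a$ let $Y_a=F_a\setminus\bigcup_\Gamma T_\Gamma(200)$. Let $u$ be a finite linear combination of functions $G_A(\cdot,y)$ with $y\notin F_a$. By (a) and (b), $|u|$ is subharmonic near $F_a$ and vanishes at infinity. We claim that

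$$|u(x)|\le C\beta(x)\,\|U^{1/2}u\|_{L^2(Y_a)},\qquad x\in D_a . \tag{3.19}$$

For a cell attached to $z\in\mathcal W$ this is the mean value inequality on $B(x,\delta(z)/100)$, where $U$ is comparable to $\delta(z)^{-2}$.

For a cell in a neck, denote the norm in (3.19) by $\mu$. The mean value inequality gives $|u|\le Cr^{-\alpha/2}\mu$ on the sphere $|x-p|=100r$, and $|u|\le CR^{-\alpha/2}\mu$ on the sphere $|x-p|=R/100$. The first sphere is absent if $r=0$, and the second if $R=\infty$. The maximum principle then gives

$$|u(x)|\le C\mu\left(R^{-\alpha/2}+r^{\alpha/2}|x-p|^{-\alpha}\right)\le C\mu\,\beta(x),$$

which proves (3.19).

By the Riesz representation theorem there is a unique vector $k_x$, in the closed span of the functions $1_{Y_a}U^{1/2}u$ in $L^2(\mathbb R^d)$, such that

$$u(x)=\langle k_x,1_{Y_a}U^{1/2}u\rangle\ \text{ for all such }u,\qquad \|k_x\|\le C\beta(x). \tag{3.20}$$

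It is supported in $Y_a$. It depends measurably on $x$, because its scalar products with a dense set of vectors in that span do.

Suppose that $x\in D_a$ and $y\in D_{a'}$ with $a\not\sim a'$, so that $F_a$ and $F_{a'}$ are disjoint. Apply (3.20) first to $G_A(\cdot,y)$ at the point $x$. Then apply it, for each $x'\in Y_a$, to $G_A(\cdot,x')$ at the point $y$. Since $G_A$ is Hermitian, the result is

$$G_A(x,y)=\langle k_x,K_Uk_y\rangle,\qquad K_U=U^{1/2}G_AU^{1/2}. \tag{3.21}$$

For such a pair we also have $\langle k_x,k_y\rangle=0$. Hence the Hermitian kernel

$$G^\sharp(x,y)=G_A(x,y)-\langle k_x,(K_U-1)k_y\rangle \tag{3.22}$$

vanishes unless $x\sim y$. By (c) and (3.9), $\|1_{Y_a}K_U1_{Y_{a'}}\|\le C$ for all $a,a'$. Therefore

$$|G^\sharp(x,y)|\le\big[G(x,y)+C\beta(x)\beta(y)\big]\,1_{x\sim y}. \tag{3.23}$$

### G. Proofs of Theorems 1 and 3

We work in $L^2(\{V>0\})$ and put $b=V^{1/2}\beta$, which is square integrable. The operator $\Phi f=\int k_y\,V^{1/2}(y)f(y)\,dy$ is bounded. With $K=V^{1/2}G^\sharp V^{1/2}$, formula (3.22) reads

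$$K_V=K+\Phi^*(K_U-1)\Phi . \tag{3.24}$$

By (c), (1.3) and (3.9), $K_U-1$ has $N(A,U)\le Cn$ positive eigenvalues. The last term of (3.24) is therefore nonpositive on a subspace of codimension at most $Cn$.

Let $d\le4$ and $B=V^{1/2}\Pi V^{1/2}$. By (3.16)–(3.18) and (3.23), Lemma 1 applies with $c_1=c$, $C_1=C$ and $J\le Cn$. Hence $K_V$ has at most $Cn$ eigenvalues larger than 1. Since $n\le C\,P(V)$, Theorem 1 is proved. $\blacksquare$

Let now $d\ge5$. We apply Lemma 2 to $(1+\varepsilon)V$, so that $B=(1+\varepsilon)V^{1/2}\Pi V^{1/2}$ has norm at most 1. Distinguishing in (3.18) the cases $\xi^2\le c\varepsilon$ and $\xi^2>c\varepsilon$, we get

$$G-\Pi\le\frac{\varepsilon}{2}\,G+C\varepsilon^{1-\alpha/2}\beta(x)\beta(y).$$

Therefore $G\le(1+\varepsilon)\Pi+C\varepsilon^{1-\alpha/2}\beta(x)\beta(y)$. Lemma 1 applies with $C_1=C\varepsilon^{1-\alpha/2}$ and gives

$$N(A,V)\le C\varepsilon^{4-d}\,P\big((1+\varepsilon)V\big).$$

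This proves Theorem 3. $\blacksquare$

### H. Proof of Theorem 2

We place many small, nearly critical wells along the edges of a complete bipartite graph. Without a field, the couplings between its two sides form a matrix of rank one. A suitable field turns this matrix into the matrix of the discrete Fourier transform.

We may assume $n\ge4$. Constants may now depend on $n$, on the graph and on $A$, but not on the large integer $m$ introduced next.

Let $g(|x-y|)$ be the Green function of $-\Delta+\kappa^2$. In the case $d\ge5$, $E=0$ we take $\kappa=0$, so that $g(s)=c_ds^{-\alpha}$ with $\alpha\ge3$. In the case $E<0$ all negative energies are equivalent by scaling, and we take $\kappa=m$ and $E=-m^2$. Then $g(s)=m^\alpha g_1(ms)$, where $g_1$ is positive, continuous and decreasing, and decays exponentially. Put

$$\Theta(\tau)=\frac1m\sum_{j=1}^m j^2g(j\tau/m),\qquad\Theta=\Theta(1). \tag{3.25}$$

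As $m\to\infty$, $\Theta$ has order $m^2\log m$ if $\kappa=0$ and $\alpha=3$, and order $m^{\alpha-1}$ in all other cases. For every fixed $s>0$,

$$m^2g(s)=o(\Theta). \tag{3.26}$$

*The graph and the field.* Choose vertices $u_1,\dots,u_n,v_1,\dots,v_n$, no four in a plane, and join each $u_k$ to each $v_l$ by a segment. These edges meet only at common endpoints. We take the $u_k$ so close to one point, and the $v_l$ so close to another at unit distance, that every edge length $\tau$ satisfies

$$|\Theta(\tau)/\Theta-1|\le\frac1{4n}\qquad\text{for all large }m. \tag{3.27}$$

Divide each edge into $m$ equal parts. Let $\mathcal G$ be the set of division points, vertices included.

We choose $A\in C_c^\infty$, independent of $m$, which vanishes near the vertices, is curl-free within a distance $3s_0>0$ of the graph, and has line integral $2\pi kl/n$ from $v_l$ to $u_k$. To construct it, take on each edge a smooth function of the longitudinal coordinate that rises by this amount along the middle third, and multiply its gradient by a narrow transverse cutoff.

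Let $\vartheta(x,y)$ be the line integral of $A$ along the segment from $y$ to $x$. Let $G_{A,\kappa}$ be the Green function of $L+\kappa^2$. For $x,y$ within $s_0$ of the graph,

$$\left|G_{A,\kappa}(x,y)-e^{i\vartheta(x,y)}g(|x-y|)\right|\le2g(s_0). \tag{3.28}$$

For $|x-y|\ge s_0$ this follows from the diamagnetic inequality $|G_{A,\kappa}|\le g$. In the ball $|x-y|<s_0$ we have $A=\nabla_x\vartheta$, so the difference solves $(L+\kappa^2)u=0$ there. Its modulus is subharmonic by Kato's inequality, and (3.28) follows from the maximum principle.

*Two discrete forms.* For $f:\mathcal G\to\mathbb C$ let $\|f\|_*^2$ be the sum of $|f|^2$ over the $2n$ vertices, and put

$$\mathcal D_A[f]=\frac12\sum_{x\ne y}g(|x-y|)\left|f(x)-e^{i\vartheta(x,y)}f(y)\right|^2-(n-1)\,\Theta\,\|f\|_*^2 . \tag{3.29}$$

Let $\mathcal D_0$ be the same form with $\vartheta=0$. It is negative on the nonzero constants. We show that for large $m$ it is positive definite on the hyperplane $\sum_kf(u_k)=0$.

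Let $f_0,\dots,f_m$ be the values of $f$ along an edge of length $\tau$. The pairs on this edge contribute $\Theta(\tau)\mathcal E$ to the first term of $\mathcal D_0$, where

$$\mathcal E=\sum_{j=1}^m\omega_je_j,\qquad \omega_j=\frac{j^2g(j\tau/m)}{m\,\Theta(\tau)},\qquad e_j=\frac m{j^2}\sum_{i=0}^{m-j}|f_{i+j}-f_i|^2 . \tag{3.30}$$

The weights $\omega_j$ add up to 1, those with $j\le m/\log^2m$ add up to $1-o(1)$, and $\omega_1\ge c/\log m$. Hence $e_1\le C\mathcal E\log m$, and there is a $j\le m/\log^2m$ with $e_j\le(1+o(1))\mathcal E$.

For this $j$, the means of the last $j$ and of the first $j$ values of $f$ differ by $j^{-1}\sum_i(f_{i+j}-f_i)$, whose modulus is at most $e_j^{1/2}$. These means differ from $f_m$ and $f_0$ respectively by at most $(je_1/m)^{1/2}=o(1)\mathcal E^{1/2}$. Thus

$$|f_m-f_0|^2\le(1+o(1))\,\mathcal E,$$

uniformly in $f$.

On the hyperplane we have $\sum_{k,l}|f(u_k)-f(v_l)|^2=n\|f\|_*^2$. We drop the pairs that do not lie on a common edge and use (3.27). For large $m$ this gives

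$$\mathcal D_0[f]\ge\left[\left(1-\frac1{2n}\right)n-(n-1)\right]\Theta\|f\|_*^2=\frac12\,\Theta\|f\|_*^2 . \tag{3.31}$$

If $\|f\|_*=0$ and $f\neq0$, then $f$ is not constant and $\mathcal D_0[f]>0$ directly. This proves the assertion on $\mathcal D_0$.

For $\mathcal D_A$ we use an $n$-dimensional space of trial functions. The values $f(v_l)$ are arbitrary, and

$$f(u_k)=n^{-1/2}\sum_le^{2\pi ikl/n}f(v_l).$$

On the edge from $v_l$ to $u_k$ we require $e^{-i\vartheta(x,v_l)}f(x)$ to be affine. The discrete Fourier transform is unitary, so

$$\sum_{k,l}\left|f(u_k)-e^{2\pi ikl/n}f(v_l)\right|^2=(n-\sqrt n)\,\|f\|_*^2 . \tag{3.32}$$

By (3.25) and (3.27), the pairs on a common edge therefore contribute at most $(1+\frac1{4n})(n-\sqrt n)\Theta\|f\|_*^2$ to (3.29).

For the other pairs, $|f(x)-e^{i\vartheta(x,y)}f(y)|\le C|x-y|\,\|f\|_*$, because $A$ vanishes near the vertices and the edges meet at nonzero angles. Points at $i$ and $i'$ steps from a common vertex, on different edges, are at a distance comparable to $(i+i')/m$. These pairs thus contribute at most

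$$C\|f\|_*^2\left[\frac1{m^2}\sum_{j=1}^{2m}j^3g(cj/m)+m^2g(c)\right]=o(\Theta)\,\|f\|_*^2 . \tag{3.33}$$

Here the first term in the bracket is $O(m^2)$ if $\kappa=0$ and $\alpha=3$, and $O(m^{\alpha-2}\log m)$ otherwise.

Since $n\ge4$, we have $(1+\frac1{4n})(n-\sqrt n)-(n-1)\le-\frac34$. Also $\sum_x|f(x)|\le Cm\|f\|_*$. Using (3.26), we conclude that for large $m$ every nonzero trial function satisfies

$$\mathcal D_A[f]+2g(s_0)\Big(\sum_x|f(x)|\Big)^2<0 . \tag{3.34}$$

We fix an $m$ for which (3.31) and (3.34) hold.

*The potential.* Consider the operator with kernel $g$ on the ball $B(0,\rho)$. Let $\Lambda$ be its largest eigenvalue and $\varphi\ge0$ the normalized eigenfunction. Put $t=(\int\varphi)^2/\Lambda$.

After rescaling to the unit ball and division by $\rho^2$, this operator converges in norm, as $\rho\to0$, to the operator with kernel $G$ on the unit ball. The largest eigenvalue of the latter is simple. Hence $\Lambda$ has order $\rho^2$, $t$ has order $\rho^{d-2}$, and the second eigenvalue is at most $(1-\gamma)\Lambda$ with a fixed $\gamma>0$. For small $\rho$ define

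$$V=\frac1\Lambda\sum_{x\in\mathcal G}(1-t\sigma_x)\,1_{B(x,\rho)}\ \ge0,\qquad
\sigma_x=\sum_{y\in\mathcal G\setminus\{x\}}g(|x-y|)-(n-1)\,\Theta\,1_{\{x\text{ is a vertex}\}} . \tag{3.35}$$

Let $K^0$ and $K^A$ be the Birman–Schwinger operators of $V$ at energy $-\kappa^2$, without and with the field. Constants may from now on depend on $m$, and $o(1)$ refers to $\rho\to0$.

For $\psi_f=\sum_xf(x)\varphi(\cdot-x)$, direct substitution gives

$$\langle\psi_f,(1-K^0)\psi_f\rangle=t\left(\mathcal D_0[f]+o(1)\|f\|^2\right). \tag{3.36}$$

Taking $f$ constant, we get $N_E(0,V)\ge1$.

The operator $K^0$ differs by $O(t)$ in norm from the direct sum, over the balls, of the operators with kernel $g/\Lambda$. Suppose that $f$ lies in the hyperplane and that $\psi^\perp$ is orthogonal to all the $\varphi(\cdot-x)$. Then the form of $1-K^0$ at $\psi_f+\psi^\perp$ is at least

$$ct\|f\|^2-Ct\|f\|\,\|\psi^\perp\|+(\gamma-Ct)\|\psi^\perp\|^2 .$$

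This is positive definite for small $\rho$, and such vectors form a subspace of codimension one. Hence $N_E(0,V)=1$.

Finally let $\psi_f^A=\sum_xf(x)e^{i\vartheta(\cdot,x)}\varphi(\cdot-x)$. For $z,z'\in B(x,\rho)$ we have $\vartheta(z,z')=\vartheta(z,x)-\vartheta(z',x)$, so the phases cancel in the diagonal terms. By (3.28),

$$\langle\psi^A_f,(1-K^A)\psi^A_f\rangle\le t\left[\mathcal D_A[f]+2g(s_0)\Big(\sum_x|f(x)|\Big)^2+o(1)\|f\|^2\right]. \tag{3.37}$$

By (3.34), for small $\rho$ this is negative for every nonzero trial function $f$. Hence $N_E(A,V)\ge n$, and Theorem 2 is proved. $\blacksquare$

## IV. THE RELATIVISTIC CASE

Consider the Klein–Gordon equation for a particle of mass $m$ in an attractive electrostatic potential $-W$, $W\ge0$. At the threshold $E=m$ it reduces to the zero-energy Schrödinger equation with

$$V=2mW+W^2\ge0 . \tag{4.1}$$

If the bound states are counted through this threshold equation, as in [2], Theorem 1 applies without change.

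Theorem 1 also covers the massless Salpeter Hamiltonian $D_A-V$, where $D_A=[(-i\nabla-A)^2]^{1/2}$, in $\mathbb R^2$ and $\mathbb R^3$. The three-dimensional case uses Theorem 1 in four dimensions. Let $V\ge0$ be bounded with compact support, let $A$ be locally square integrable, and let $N_{\rm rel}(A,V)$ be the number of negative eigenvalues. Then, with the constant of Theorem 1,

$$N_{\rm rel}(A,V)\le C\,N_{\rm rel}(0,V). \tag{4.2}$$

To prove this, add a coordinate $t$. Extend $A$ independently of $t$, with zero last component, and put $V_\eta(x,t)=\eta^{-1}V(x)1_{\{|t|<\eta\}}$. The Green operator of the extended magnetic Laplacian is $e^{-|t-t'|D_A}/(2D_A)$. After the substitution $t=\eta\tau$, the Birman–Schwinger operator $K^A_\eta$ of $V_\eta$ has the operator-valued kernel

$$V^{1/2}\,e^{-\eta|\tau-\tau'|D_A}\,D_A^{-1}\,V^{1/2} \tag{4.3}$$

with respect to the measure $d\tau/2$ on $(-1,1)$.

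By the spectral theorem, $\|K^A_\eta-K^A_0\|\le2\eta\|V\|_\infty$. The nonzero spectrum of $K_0^A$ is that of $V^{1/2}D_A^{-1}V^{1/2}$, which is the Birman–Schwinger operator of $D_A-V$.

Let $\nu(K;s)$ be the dimension of the spectral subspace of $K$ above $s$. For $s>s'>1$ and small $\eta$, Theorem 1 applied to $V_\eta/s'$ gives

$$\nu(K_0^A;s)\le\nu(K_\eta^A;s')\le C\,\nu(K_\eta^0;s')\le C\,\nu(K_0^0;1). \tag{4.4}$$

Letting $s$ decrease to 1, we obtain (4.2).
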